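\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ass}[theo]{Assumption}
\newtheorem{rem}[theo]{Remark}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\re}{{\mathrm{Re}\,}}
\newcommand{\im}{{\mathrm{Im}\,}}

\title{Hyperbolic systems of conservation laws\\ without local solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study systems of conservation laws in several space variables whose symbol is uniformly diagonalizable, with real eigenvalues, at every state. Local existence for smooth data is classical when the symbol has a smooth symmetrizer. We show that this extra condition cannot be dropped. For an explicit system of seven equations in three space variables, a generic $C^\infty$ periodic datum has no weak solution on any time interval. For an explicit system of two equations in two space variables with cubic flux, there are arbitrarily small $C^\infty$ data with no Lipschitz solution near the origin. The first result rests on a general instability criterion, obtained by quantizing the localization at a multiple characteristic.
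\end{abstract}

\section{Introduction}

We are concerned with local existence for the Cauchy problem
\begin{equation}
\label{eq:cl}
\D_tU+\sum_{j=1}^d\D_{x_j}F_j(U)=0,\qquad U(0,x)=U_0(x),
\end{equation}
where $U$ takes values in $\RR^m$ and the fluxes $F_j$ are $C^\infty$ on $\RR^m$. Write $A(U,\xi)=\sum\xi_jF_j'(U)$ and $D=-i\D$. The system is called \emph{hyperbolic} if $A(U,\xi)$ is always diagonalizable with real eigenvalues \cite{Da}. Our examples satisfy a stronger condition.

\begin{ass}
\label{ass:hyp}
For every compact $K\subset\RR^m$ there are $C>0$ and symmetric matrices $S(U,\xi)$, $U\in K$, $\xi\in\RR^d$, such that $C^{-1}\le S\le C$ and $SA$ is symmetric.
\end{ass}

We then call \eqref{eq:cl} \emph{uniformly hyperbolic}. By the Kreiss matrix theorem, this says that the linearizations at constant states are well-posed in $L^2$, with bounds that are locally uniform in the state.

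\begin{defi}
Let $\omega$ be open in $\RR^d$ or in the torus $\TT^d$. A \emph{weak solution} in $[0,T)\times\omega$ is a function $U$ such that $U$ and the $F_j(U)$ are locally integrable there, and
\[
\iint\Big(U\cdot\D_t\Phi+\sum_jF_j(U)\cdot\D_{x_j}\Phi\Big)dx\,dt+\int U_0\cdot\Phi(0,x)\,dx=0
\]
for all $\Phi\in C_0^\infty([0,T)\times\omega)$. No entropy condition is imposed.
\end{defi}

The classical existence theorem asks for regularity of the symmetrizer $S$.

\begin{theo}[see \cite{BS,Ma,Me08}]
\label{thm:classical}
Suppose that $S$ can be chosen $C^\infty$ in $(U,\xi)$ for $\xi\neq0$, and homogeneous of degree $0$ in $\xi$. If $U_0\in H^s(\TT^d)$ with $s>1+d/2$, then \eqref{eq:cl} has a unique solution in $C([0,T];H^s)$ for some $T>0$.
\end{theo}

This covers systems with a uniformly convex entropy \cite{FL} and systems with characteristics of constant multiplicity. To our knowledge it has remained open whether the regularity of $S$ may be omitted, that is, \emph{whether a hyperbolic system of conservation laws always has a local solution for smooth data}. In applications the pointwise condition is often taken as the criterion for well-posedness (see for instance \cite{KO}), and the regularity of the diagonalization has to be checked separately, as in \cite{CS}. The nonlinear ill-posedness theorems of \cite{Me05,LMX,LNT,Mo} start from a non-real eigenvalue or from a transition out of the hyperbolic region, so they do not bear on the question.

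For linear systems with variable coefficients a bounded symmetrizer is known to be insufficient \cite{St,Me14,CM}. The example that matters here is M\'etivier's \cite{Me14}:
\begin{equation}
\label{eq:Met}
\D_t+A_1\D_x+xA_2\D_y,\qquad
A_1=\begin{pmatrix}0&1&0\\1&0&0\\0&0&0\end{pmatrix},\quad
A_2=\begin{pmatrix}0&a&1\\-a&0&0\\1+a^2&0&0\end{pmatrix}.
\end{equation}
Its pencil is strictly hyperbolic for every $a$, since
\begin{equation}
\label{eq:det}
\det(\tau+p_1A_1+p_2A_2)=\tau(\tau^2-p_1^2-p_2^2).
\end{equation}

\begin{theo}[{\cite[Section 3]{Ni}}]
If $a$ is real and non-zero, the Cauchy problem for \eqref{eq:Met} is ill-posed in $C^\infty$.
\end{theo}

We borrow the explanation that Nishitani \cite{Ni} gives for this. The system is strictly hyperbolic transversally to the manifold $\Sigma$ of its multiple characteristics, and so it has a bounded symmetrizer. But the transversal variables $\xi$ and $x\eta$ do not commute. Once they are quantized one finds a harmonic oscillator, whose ground state has a non-real frequency of size $\sqrt{|\eta|}$.

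One may replace $x$ in \eqref{eq:Met} by a new unknown $q$ with $\D_tq=0$. The resulting quasilinear system is not in conservation form, and writing $\D_y(qA_2W)$ instead of $qA_2\D_yW$ creates a Jordan block. Moreover, for general data the coefficients of the linearized system are merely smooth and depend on time, so the exact solutions used in \cite{Ni} are not available.

In this paper we answer the question in the negative. In Section \ref{sec:mode} we show that, for any system of conservation laws, a growing mode of the quantized localization along a smooth solution is an obstruction to well-posedness (Theorem \ref{thm:holder}). In Section \ref{sec:generic} we exhibit a uniformly hyperbolic system with $m=7$, $d=3$ for which generic smooth data have no weak solution at all (Theorem \ref{thm:generic}). In Section \ref{sec:two} we give a uniformly hyperbolic system with $m=d=2$, and smooth data for which it has no Lipschitz solution (Theorem \ref{thm:two}). Scalar laws are covered by Theorem \ref{thm:classical}, so two is the least possible number of equations.

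The two examples complement each other. The first is triangular, and its conclusion concerns generic data and all weak solutions. The second is fully coupled, but its conclusion concerns particular data and Lipschitz solutions only.

\section{The quantized localization has a growing mode}
\label{sec:mode}

Let
\[
P=\D_t+B(t,x,\D_x),\qquad B(t,x,\xi)=\sum_{j=1}^d\xi_jB_j(t,x),
\]
where the real matrices $B_j$ are $C^\infty$ near the origin in $\{t\ge0\}$. If $\bar U$ is a smooth solution of \eqref{eq:cl} and $B=A(\bar U,\xi)^{T}$, then $-P$ is the transpose of the linearization at $\bar U$.

Fix a real $(\tau_0,\xi_0)$, $\xi_0\neq0$, such that $-\tau_0$ is a semisimple eigenvalue of $B(0,0,\xi_0)$, and let $\Pi$ be its spectral projector. The \emph{localization} is $\tau+M(t,x,\xi)$, acting on the range of $\Pi$, where
\[
M(t,x,\xi)=\Pi\Big(B(0,0,\xi)+t\,\D_tB(0,0,\xi_0)+x\cdot\D_xB(0,0,\xi_0)\Big)\Pi .
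\]

\begin{ass}
\label{ass:loc}
(i) One can write $M=p_0I+\sum_{j=1}^kp_jM_j$ with real linear forms $p_j(t,x,\xi)$, in such a way that $\sum_{j=1}^kp_jM_j$ has real simple eigenvalues for every $(p_1,\dots,p_k)\in\RR^k\setminus\{0\}$.

(ii) There are $\bar x,\bar\xi\in\RR^d$ and $c\in\RR$ with $M(1,\bar x,\bar\xi)=cI$.
\end{ass}

Condition (i) is the transversal strict hyperbolicity of \cite{Ni}, required at one point only. Condition (ii) says that the localization is constant along some direction on which $dt\neq0$.

\begin{defi}
The \emph{quantized localization} is the operator
\[
G=iM(0,X,D_X)-\bar x\cdot\D_X+i\bar\xi\cdot X
\]
on Schwartz functions of $X\in\RR^d$ with values in the range of $\Pi$. A \emph{growing mode} is a non-zero $\psi\in\cS$ such that $G\psi=\mu\psi$ with $\re\mu>0$.
\end{defi}

Along a solution $\bar U$, the operator $G$ depends only on the first jet of the datum at the origin.

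\begin{theo}
\label{thm:holder}
Let $\cO=[0,T)\times\omega$, where $\omega$ is a bounded neighborhood of $0$, and let $\bar U$ be a solution of \eqref{eq:cl} which is $C^\infty$ on $\overline\cO$. Suppose that $B=A(\bar U,\xi)^T$ satisfies Assumption \ref{ass:loc} and that $G$ has a growing mode. Then for every $n\ge1$ and $\alpha\in(1/2,1]$ there is a sequence $V_k\in C_0^\infty(\omega)$, tending to $0$ in $H^n$, with the following property. If $U_k$ are uniformly bounded weak solutions in $\cO$ with data $\bar U(0)+V_k$, then
\[
\|U_k-\bar U\|_{L^2(\cO)}\big/\|V_k\|_{H^n}^\alpha\to\infty .
\]
\end{theo}

The conclusion is of the type obtained in \cite{Me05,LNT}, but no loss of hyperbolicity is assumed. It follows from the next proposition, which is also the basis of Section \ref{sec:generic}.

\begin{prop}
\label{pro:test}
Suppose that $P$ satisfies Assumption \ref{ass:loc} and that $G$ has a growing mode. Let $N\ge1$ be an integer and $\cO$ a neighborhood of the origin in $\{t\ge0\}$. Then there are a sequence $h\to0$ and real valued $\Phi_h\in C_0^\infty(\cO)$ such that
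\begin{equation}
\label{eq:test}
\|\Phi_h(0)\|_{L^2}=1,\qquad \|P\Phi_h\|_{L^\infty}\le h^N,\qquad \|\Phi_h\|_{C^n}\le C_nh^{-2n-d-1}\quad(n\ge0).
\end{equation}
\end{prop}

We need two lemmas. On $\cS(\RR^d)$ we use the norms $|f|_n=\sum_{|\alpha|+|\beta|\le n}\|X^\alpha\D^\beta f\|_{L^2}$. On a torus $|f|_n$ denotes the $H^n$ norm.

\begin{lem}
\label{lem:group}
Under Assumption \ref{ass:loc}, $G$ generates a group $E(\sigma)=e^{\sigma G}$ on $\cS$. There is $C_0$, independent of $n$, such that
\begin{equation}
\label{eq:crude}
|E(\sigma)f|_n\le C_ne^{C_0\sigma}|f|_n,\qquad\sigma\ge0,\quad n\ge0 .
\end{equation}
\end{lem}

\begin{proof}
For $p=(p_1,\dots,p_k)\ne0$ let $\Pi_l(p)$ be the eigenprojectors of $\sum p_jM_j$. Then $S(p)=\sum\Pi_l^*\Pi_l$ is smooth, homogeneous of degree $0$ and positive definite, and it symmetrizes $\sum p_jM_j$. Take $\chi\in C_0^\infty(\RR^k)$ with $0\le\chi\le1$ and $\chi=1$ near $0$, and put
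\[
S_R(p)=\chi(p/R)I+(1-\chi(p/R))S(p).
\]
We have $S_R\ge c_0>0$, and the derivatives of $S_R$ of order $l$ are $O(R^{-l})$. Let $\mathsf S$ be the Weyl quantization of $S_R(p(0,X,\Xi))$. By the Calder\'on--Vaillancourt theorem $\mathsf S$ is bounded. The same theorem and the composition formula, applied to $(S_R-c_0/2)^{1/2}$, give $\mathsf S\ge c_0/4$ for large $R$. Fix such an $R$.

The symbol $g$ of $G$ is linear. Hence the symbol of $\mathsf SG+G^*\mathsf S$ is exactly $S_Rg+g^*S_R$ plus Poisson brackets of $S_R$ with $g$ and $g^*$. The scalar part of $g$ is purely imaginary, so $S_Rg+g^*S_R$ is a compactly supported function of $p$. The brackets are bounded with all their derivatives. Therefore
\[
|\re(\mathsf SGf,f)|\le C|f|_0^2,\qquad f\in\cS .
\]
The same argument applies to $G^*$, with its own symmetrizer. A regularizer $\chi_1(\delta X)\chi_1(\delta D)$, $\chi_1\in C_0^\infty$, has a commutator of norm $O(\delta)$ with $G$ and with $G^*$, so $\cS$ is a core for their maximal realizations. By the Hille--Yosida theorem $G$ generates a group on $L^2$, with $\|E(\sigma)\|\le Ce^{C|\sigma|}$.

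Conjugating $G$ by a translation or a modulation adds a constant matrix, linear in the parameter. Differentiating Duhamel's formula in this parameter gives, for $Z=X_j$ or $\D_{X_j}$,
\[
ZE(\sigma)=E(\sigma)Z+\int_0^\sigma E(\sigma-\sigma')[Z,G]E(\sigma')\,d\sigma' ,
\]
where $[Z,G]$ is a constant matrix. Induction on $n$ yields $|E(\sigma)f|_n\le C_n(1+|\sigma|)^ne^{C|\sigma|}|f|_n$.
\end{proof}

\begin{lem}
\label{lem:rate}
Let $E(\sigma)$, $\sigma\ge0$, be linear maps on $\cS(\RR^d)$, or on the $C^\infty$ functions on a torus, which satisfy \eqref{eq:crude}. Suppose that
\[
\gamma=\sup_f\ \limsup_{\sigma\to\infty}\ \sigma^{-1}\log|E(\sigma)f|_0
\]
is positive. Then for every $\eps>0$ and $n$ there are $n'$ and $C$ such that
\begin{equation}
\label{eq:rate}
|E(\sigma)f|_n\le Ce^{(\gamma+\eps)\sigma}|f|_{n'},\qquad\sigma\ge0 .
\end{equation}
\end{lem}

\begin{proof}
Note that $\gamma\le C_0$. The seminorms $e^{-(\gamma+\eps/2)\sigma}|E(\sigma)f|_0$ are bounded in $\sigma$ for each $f$. The Banach--Steinhaus theorem gives \eqref{eq:rate} for $n=0$, with $\eps/2$ in place of $\eps$. For general $n$ use $|f|_n\le C|f|_0^{1-n/l}|f|_l^{n/l}$, estimate the last factor by \eqref{eq:crude}, and take $l$ so large that $C_0n/l\le\eps/2$.
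\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:test}]
The scaling is that of the asymptotic solutions in \cite{IP,Ho}. As in Grenier's method \cite{Gr}, we start from a solution of nearly maximal growth, so that the correctors cannot overtake it.

Let $E(\sigma)=e^{\sigma G}$. The growing mode shows that $\gamma>0$. Put $K=N+d+3$ and $\eps=\gamma/(8K)$. There are $\psi\in\cS$ and a sequence $s_0\to\infty$ such that
\[
|E(s_0)\psi|_0\ge e^{(\gamma-\eps)s_0}.
\]
Define $h$ by $e^{\gamma s_0}=h^{-K}$. Then $e^{\eps s_0}=h^{-1/8}$ and $s_0=O(\log(1/h))$.

Introduce the variables and the phase
\[
t=hs,\quad x=h(X+\bar xs),\quad
\Theta=\frac{\tau_0t+\xi_0\cdot x}{h^2}+s\,\bar\xi\cdot X+\frac{\bar\xi\cdot\bar x-c}{2}\,s^2 .
\]
With $J=K+2$, Taylor's formula gives
\begin{align*}
h^2e^{-i\Theta}Pe^{i\Theta}
&=i\tau_0+h\big(\D_s-\bar x\cdot\D_X+i\bar\xi\cdot X-ics\big)\\
&\qquad+B\big(hs,\,h(X+\bar xs),\,i\xi_0+h(\D_X+is\bar\xi)\big)\\
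&=P_0+hP_1+\dots+h^JP_J+h^{J+1}R .
\end{align*}
Here $P_0=i(\tau_0+B(0,0,\xi_0))$, and the $P_l$ are differential operators whose coefficients are polynomials in $(s,X)$. The remainder $R$ is of first order in $X$, with coefficients $O((1+s+|X|)^{J+2})$ for $(t,x)$ near the origin. By Assumption \ref{ass:loc}(ii),
\[
\Pi P_1\Pi=\D_s-\bar x\cdot\D_X+i\bar\xi\cdot X-ics+iM(s,X+\bar xs,D_X+s\bar\xi)=\D_s+G .
\]

Call a family $f(s,X)$, depending on $s_0$, \emph{admissible} if for all $l,n$ there is $C$ such that
\[
|\D_s^lf(s)|_n\le C(1+s_0)^Ce^{(\gamma+\eps)(s_0-s)},\qquad0\le s\le s_0 .
\]
The operators $P_l$ preserve admissibility. If $r$ is admissible, then by \eqref{eq:rate} so is the solution
\[
f(s)=-\int_s^{s_0}E(s'-s)r(s')\,ds'
\]
of $(\D_s+G)f=r$, $f(s_0)=0$.

Put $\phi_0=E(s_0-s)\psi$, which is admissible. For $j\ge1$ define $\phi_j=\phi_j'+\phi_j''$, with $\phi_j'$ in the range and $\phi_j''$ in the kernel of $\Pi$, by
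\begin{gather*}
P_0\phi_j''=-(I-\Pi)\sum_{l=1}^jP_l\phi_{j-l},\\
(\D_s+G)\phi_j'=-\Pi P_1\phi_j''-\Pi\sum_{l=2}^{j+1}P_l\phi_{j+1-l},\qquad\phi_j'(s_0)=0 .
\end{gather*}
This is possible because $P_0$ is invertible on the kernel of $\Pi$. All the $\phi_j$ are admissible, and $\sum_{l=0}^jP_l\phi_{j-l}=0$ for every $j$.

Take $\chi\in C_0^\infty(\RR^d)$ with small support and equal to $1$ near $0$. Take $\vartheta\in C^\infty(\RR)$ vanishing on $(-\infty,1/2]$ and equal to $1$ on $[1,\infty)$. For $t\ge0$ set
\[
\Psi=\chi(x)\,\vartheta(s_0-s)\,e^{i\Theta}\sum_{j=0}^Jh^j\phi_j(s,X).
\]
As $hs_0\to0$, the support of $\Psi$ lies in $\cO$ for small $h$. Admissible families are $O(h^{-K-1/4})$ in every norm $|\cdot|_n$. Therefore $\|\Psi\|_{C^n}\le C_nh^{-2n-K-1/4}$, and
\[
\|\Psi(0)\|_{L^2}\ge h^{d/2}\big(h^{-K+1/8}-Ch^{-K+3/4}\big)-O(h^\infty)\ge\tfrac12h^{d/2-K+1/8}.
\]
There are three contributions to $P\Psi$. The truncation of the expansion gives $O(h^{J-1-K-1/4})=O(1)$. The derivatives of $\chi$ give $O(h^\infty)$, since $|X|\ge c_1/h$ on their support. The derivative of $\vartheta$ is supported where $s_0-s\le1$, and gives $O(h^{-1}(1+s_0)^C)$. Thus $\|P\Psi\|_{L^\infty}\le Ch^{-2}$.

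Since $P$ is real, we may replace $\Psi$ by its real or its imaginary part, whichever has the larger $L^2$ norm at $t=0$. Dividing by this norm gives \eqref{eq:test} for small $h$, because $K-d/2-2-1/8>N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Put $c_2=2n+d+1$. Choose integers $L$ with $(2\alpha-1)L>3c_2$ and $N=L+c_2+1$. Let $\Phi_h$ be given by Proposition \ref{pro:test}, and take the perturbations $V_h=\delta\Phi_h(0)$ with $\delta=h^L$. Then $\|V_h\|_{H^n}\le C\delta h^{-c_2}\to0$.

Let $U$ be a corresponding weak solution, and put $V=U-\bar U$ and
\[
Q_j=F_j(U)-F_j(\bar U)-F_j'(\bar U)V=O(|V|^2).
\]
Subtracting the weak formulations for $U$ and $\bar U$ gives
\[
\delta=-\iint\Big(V\cdot P\Phi_h+\sum_jQ_j\cdot\D_{x_j}\Phi_h\Big)dx\,dt
\le Ch^N\|V\|_{L^2}+Ch^{-c_2}\|V\|_{L^2}^2 .
\]
If $\|V\|_{L^2}\le C\|V_h\|_{H^n}^\alpha$ along a subsequence, the right-hand side is at most $Ch^{N-c_2}\delta^\alpha+Ch^{-3c_2}\delta^{2\alpha}=o(\delta)$. This is absurd.
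\end{proof}

\section{Generic data have no weak solution}
\label{sec:generic}

\subsection{Example}

We let the coefficient of \eqref{eq:Met} be carried by a wave that is faster than all the others. This is what keeps the conservation form hyperbolic. Consider the real symmetric $4\times4$ matrices
\[
\Gamma_1=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\quad
\Gamma_2=\begin{pmatrix}0&I\\I&0\end{pmatrix},\quad
\Gamma_3=\begin{pmatrix}0&J\\-J&0\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]
which satisfy $(\sum\xi_j\Gamma_j)^2=|\xi|^2$. The unknown is $U=(q,W)\in\RR^4\times\RR^3$. We write $\theta=q_1$ and $\D_j=\D_{x_j}$. With $A_1,A_2$ as in \eqref{eq:Met} and $a\in\RR$, the system is
\begin{equation}
\label{eq:seven}
\begin{cases}
\D_tq+2\big(\Gamma_1\D_1q+\Gamma_2\D_2q+\Gamma_3\D_3q\big)=0,\\[3pt]
\D_tW+\D_1(A_1W)+\D_2(\cos\theta\,A_2W)+\D_3(\sin\theta\,A_2W)=0 .
\end{cases}
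\end{equation}

\begin{lem}
The system \eqref{eq:seven} is uniformly hyperbolic, and its characteristic speeds do not depend on $a$.
\end{lem}

\begin{proof}
Let $|\xi|=1$ and $p=\xi_2\cos\theta+\xi_3\sin\theta$. The matrix $A(U,\xi)$ is block triangular, with diagonal blocks $2\sum\xi_j\Gamma_j$ and $\xi_1A_1+pA_2$. The first block is symmetric with eigenvalues $\pm2$. By \eqref{eq:det} the second has eigenvalues $0,\pm(\xi_1^2+p^2)^{1/2}$, which lie in $[-1,1]$. It has a symmetrizer that is homogeneous of degree $0$ and smooth in $(\xi_1,p)\neq0$, hence uniformly bounded and positive. Where $\xi_1=p=0$ the block vanishes and we use the identity. As the spectra of the two blocks are disjoint, the off-diagonal block is removed by a conjugation that is continuous in $(U,\xi)$.
\end{proof}

\subsection{Ill-posedness}

\begin{theo}
\label{thm:generic}
Let $a\neq0$. The data $U_0\in C^\infty(\TT^3;\RR^7)$ for which \eqref{eq:seven} has a weak solution in $[0,T)\times\TT^3$, for some $T>0$, form a meagre subset of $C^\infty(\TT^3;\RR^7)$. In particular, every $C^\infty$ neighborhood of every smooth datum contains data with no weak solution.
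\end{theo}

The first equation of \eqref{eq:seven} is symmetric hyperbolic with constant coefficients. For smooth $q_0$ it has a smooth global solution $q$, which depends continuously on $q_0$ and, by duality, is the only weak solution. The second equation then reads
\begin{equation}
\label{eq:weakW}
\iint P\Phi\cdot W\,dx\,dt+\int W_0\cdot\Phi(0)\,dx=0,\qquad
P=\D_t+A_1^T\D_1+A_2^T(\cos\theta\,\D_2+\sin\theta\,\D_3).
\end{equation}
Call $q_0$ \emph{critical} if there is $x^0\in\TT^3$ such that
\begin{equation}
\label{eq:crit}
\D_t\theta(0,x^0)=0,\qquad\D_1\theta(0,x^0)\neq0 .
\end{equation}

\begin{lem}
\label{lem:dense}
Critical data are dense in $C^\infty(\TT^3;\RR^4)$.
\end{lem}

\begin{proof}
At $t=0$ the function $\D_t\theta=-2(\D_1q_1+\D_2q_3+\D_3q_4)$ has mean zero, so it vanishes at some $x^0$. If $\D_1q_1(0,x^0)=0$, add $\delta\,(\sin(x_1-x_1^0),\,0,\,-\sin(x_2-x_2^0),\,0)$ to $q_0$, with $\delta\neq0$ small. This leaves $\D_t\theta(0,x^0)$ unchanged and makes $\D_1\theta(0,x^0)=\delta$.
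\end{proof}

\begin{lem}
\label{lem:mode}
If $a\ne0$ and \eqref{eq:crit} holds, then $P$ satisfies the hypotheses of Proposition \ref{pro:test} at $(0,x^0)$.
\end{lem}

\begin{proof}
Translate $x^0$ to $0$. After a rotation of the local coordinates $(x_2,x_3)$ we may assume that $\theta(0,0)=0$. Take $\tau_0=0$ and $\xi_0=(0,0,\pm1)$. Then $B(t,x,\xi_0)=\pm\sin\theta\,A_2^T$ vanishes at the origin, so $\Pi=I$. Since $\D_t\theta(0,0)=0$,
\[
M=\xi_1A_1^T+(\xi_2+k\cdot x)A_2^T,\qquad k=\pm\nabla_x\theta(0,0).
\]
Choose the sign so that $k_1>0$. By \eqref{eq:det}, Assumption \ref{ass:loc} holds with $\bar x=\bar\xi=0$ and $c=0$.

Write $\D=\D_{X_1}$ and $\mathsf p=D_{X_2}+k\cdot X$, so that $[\D,\mathsf p]=k_1$. Then
\[
G\begin{pmatrix}f_1\\f_2\\f_3\end{pmatrix}
=\begin{pmatrix}(\D-ia\mathsf p)f_2+i(1+a^2)\mathsf pf_3\\(\D+ia\mathsf p)f_1\\i\mathsf pf_1\end{pmatrix},
\qquad
G^2\begin{pmatrix}f\\0\\0\end{pmatrix}
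=\begin{pmatrix}(\D^2-\mathsf p^2+iak_1)f\\0\\0\end{pmatrix}.
\]
The Gaussian
\[
f=\exp\Big(-\frac{k_1}4(X_1^2+X_2^2)-X_3^2-i\Big(\frac{k_1}2X_1X_2+\frac{k_2}2X_2^2+k_3X_2X_3\Big)\Big)
\]
satisfies $\mathsf pf=\frac{k_1}2(X_1+iX_2)f=-\D f$. Since $(\D-\mathsf p)(\D+\mathsf p)=\D^2-\mathsf p^2+k_1$, we get $(\D^2-\mathsf p^2)f=-k_1f$.

Thus $e=(f,0,0)^T$ satisfies $G^2e=k_1(ia-1)e$. The number $k_1(ia-1)$ is not real, so it has a square root $\mu$ with $\re\mu>0$. Then $\psi=(G+\mu)e$ has first component $\mu f\neq0$, and $G\psi=\mu\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let ${\mathcal E}_n$ be the set of data $(q_0,W_0)$ for which \eqref{eq:weakW} holds, for all $\Phi\in C_0^\infty([0,1/n)\times\TT^3)$, with $W\,dx\,dt$ replaced by some vector measure on $[0,1/n]\times\TT^3$ of total variation at most $n$. Every datum that has a weak solution belongs to some ${\mathcal E}_n$. The coefficients of $P$ depend continuously on $q_0$, and bounded sets of measures are weakly compact, so ${\mathcal E}_n$ is closed. It remains to show that it has no interior point.

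Otherwise, by Lemma \ref{lem:dense}, there is an interior point $(q_0,W_0)$ with $q_0$ critical. There are then $l$ and $\delta>0$ such that $(q_0,W_0+V)\in{\mathcal E}_n$ whenever $V$ is smooth and $\|V\|_{C^l}\le\delta$. The data $(q_0,W_0+V)$ and $(q_0,W_0)$ have the same operator $P$. Subtracting their weak formulations we find
\[
\Big|\int V\cdot\Phi(0)\,dx\Big|\le2n\,\|P\Phi\|_{L^\infty}.
\]
By Lemma \ref{lem:mode} we can take for $\Phi$ the functions $\Phi_h$ of Proposition \ref{pro:test}, with $N=2l+5$. With $V=\delta\,\Phi_h(0)/\|\Phi_h(0)\|_{C^l}$ this gives $\delta\le2nC_lh^{N-2l-4}=2nC_lh$, which fails for small $h$.

The last assertion of the theorem follows from Baire's theorem.
\end{proof}

\begin{rem}
The triple characteristics of $P$ form the manifold $\Sigma=\{\tau=\xi_1=p=0\}$. The first condition in \eqref{eq:crit} says that $\D_t$, the Hamilton field of the factor $\tau$, is tangent to $\Sigma$. The second says that $\Sigma$ is not involutive. In the language of \cite{Ni}, the propagation cone is incompatible with $\Sigma$ at that point. On the torus the conservation of $\int\theta\,dx$ forces generic data into this situation.
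\end{rem}

\subsection{Well-posedness}

\begin{prop}
If $a=0$, then \eqref{eq:seven} has a global smooth solution for every $U_0\in C^\infty(\TT^3;\RR^7)$.
\end{prop}

\begin{proof}
The matrices $A_1$ and $A_2$ are then symmetric. Once $q$ is known, the second equation is a linear symmetric hyperbolic system with smooth coefficients.
\end{proof}

So an arbitrarily small change of the flux, which alters none of the characteristic speeds, turns global existence for all smooth data into non-existence for generic smooth data.

\section{Two equations are enough}
\label{sec:two}

\subsection{Example}

For $U=(u,v)$ and $(x,y)\in\RR^2$ consider
\begin{equation}
\label{eq:two}
\begin{cases}
\D_tu+\D_xu+\D_y\big((v-u)^3+v^3-2u^3\big)=0,\\[3pt]
\D_tv-\D_xv+\D_y\big((3u-v)^3+3u^3\big)=0 .
\end{cases}
\end{equation}
We write it as $\D_tU+Z\D_xU+\D_yg(U)=0$ with $Z={\rm diag}(1,-1)$. The Jacobian of $g$ is
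\[
g'=\begin{pmatrix}g_{11}&g_{12}\\g_{21}&g_{22}\end{pmatrix}
=\begin{pmatrix}-3(v-u)^2-6u^2&3(v-u)^2+3v^2\\[2pt]9(3u-v)^2+9u^2&-3(3u-v)^2\end{pmatrix}.
\]
The quadratic forms $g_{12}$ and $g_{21}$ are positive definite. Hence
\[
S(U)=|U|^{-2}\,{\rm diag}(g_{21},g_{12}),\qquad S(0)=I,
\]
is bounded and uniformly positive on $\RR^2$, and it symmetrizes both $Z$ and $g'$. So \eqref{eq:two} is uniformly hyperbolic. The symmetrizer is independent of the frequency and smooth except at $U=0$.

\begin{theo}
\label{thm:two}
There are data $U_0\in C_0^\infty(\RR^2;\RR^2)$, arbitrarily close to $0$ in $C^\infty$, such that \eqref{eq:two} has no Lipschitz solution in $[0,T)\times\omega$ for any $T>0$ and any neighborhood $\omega$ of the origin.
\end{theo}

The symbol $\xi Z+\eta g'(U)$ has simple eigenvalues except on the set $\{U=0,\ \xi=0\}$. The system is invariant under
\begin{equation}
\label{eq:scale}
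U\longmapsto\rho\,U(\lambda t,\lambda x,\lambda\rho^{-2}y),
\end{equation}
which for $\rho\to0$ concentrates solutions on that set. Like \eqref{eq:Met}, it therefore serves as its own localization, and an instability with a finite growth rate is turned by scaling into ill-posedness. We look for such an instability in the region $U\neq0$.

\subsection{Instability}

For any smooth $2\pi$-periodic functions $u_0,v_0$,
\begin{equation}
\label{eq:bg}
\bar U=\big(u_0(x-t),\,v_0(x+t)\big)
\end{equation}
solves \eqref{eq:two}. The linearized equation is
\begin{equation}
\label{eq:lin}
\D_tV+Z\D_xV+g'(\bar U)\D_yV=0 .
\end{equation}
We consider it on the torus $\TT_\nu=(\RR/2\pi\ZZ)\times(\RR/2\pi\nu^{-1}\ZZ)$. The next lemma is an averaging argument of the kind used for resonant wave interactions \cite{MR,JMR}.

\begin{lem}
\label{lem:floquet}
There are $\nu>0$ and smooth profiles with $0\le u_0\le1\le v_0\le2$ such that \eqref{eq:lin} has a real smooth solution on $\TT_\nu$ whose $L^2$ norm grows exponentially along the times $t\in2\pi{\mathbb N}$.
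\end{lem}

\begin{proof}
Substitute $V=e^{i\nu y}\big(f_1(t,x-t),f_2(t,x+t)\big)$. Then $\D_tf=-i\nu\cA(t)f$, where
\begin{align*}
(\cA(t)f)_1(r)&=g_{11}\,f_1(r)+g_{12}\,f_2(r+2t),&&g'\text{ taken at }(u_0(r),v_0(r+2t)),\\
(\cA(t)f)_2(r)&=g_{21}\,f_1(r-2t)+g_{22}\,f_2(r),&&g'\text{ taken at }(u_0(r-2t),v_0(r)).
\end{align*}
These operators are uniformly bounded on $L^2(\RR/2\pi\ZZ)^2$, strongly continuous and $2\pi$-periodic in $t$. By the Picard series, the period map is
\begin{equation}
\label{eq:mono}
{\mathcal M}_\nu=I-2\pi i\nu\,(\cA+O(\nu))
\end{equation}
in operator norm, where $\cA$ is the mean of $\cA(t)$. Denoting the mean over the circle by $\langle\cdot\rangle$, we have
\begin{align*}
(\cA f)_1(r)&=\langle g_{11}(u_0(r),v_0)\rangle f_1(r)+\langle g_{12}(u_0(r),v_0)f_2\rangle,\\
(\cA f)_2(r)&=\langle g_{21}(u_0,v_0(r))f_1\rangle+\langle g_{22}(u_0,v_0(r))\rangle f_2(r).
\end{align*}

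We claim that $\cA$ has an eigenvalue with positive imaginary part for suitable smooth profiles. First let $(u_0,v_0)$ be $(0,1)$ on one half of the circle and $(1,2)$ on the other. The values of $g_{ij}(u,v)$, with rows $u=0,1$ and columns $v=1,2$, are
\[
g_{11}:\begin{pmatrix}-3&-12\\-6&-9\end{pmatrix},\quad
g_{22}:\begin{pmatrix}-3&-12\\-12&-3\end{pmatrix},\quad
g_{12}:b=\begin{pmatrix}6&24\\3&15\end{pmatrix},\quad
g_{21}:b'=\begin{pmatrix}9&36\\45&18\end{pmatrix}.
\]
The rows of the first matrix and the columns of the second all have mean $-15/2$. So on the invariant space of functions that are constant on each half circle,
\[
\cA=-\frac{15}2I+\frac12\begin{pmatrix}0&b\\b'^T&0\end{pmatrix}.
\]
Since $\det b=18$ and $\det b'=-1458$, the real matrix $bb'^T$ has a negative eigenvalue. Hence $\cA$ has a pair of non-real conjugate eigenvalues.

For arbitrary bounded profiles, $\cA=\cA_0+\cA_1$, where $\cA_0$ is multiplication by real functions. The operator $\cA_1$ has rank at most $6$, because $g_{12}$ and $g_{21}$ are quadratic forms. The spectrum of $\cA$ in $\im z>0$ is therefore the zero set of
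\[
\Delta(z)=\det\big(I+\cA_1(\cA_0-z)^{-1}\big).
\]
This function is holomorphic and tends to $1$ as $z\to i\infty$. It is a $6\times6$ determinant whose entries are integrals of continuous functions of $z$, the profiles and their moments. When the step profiles are mollified, $\Delta$ converges locally uniformly by dominated convergence. By Hurwitz's theorem there are smooth profiles, with $0\le u_0\le1\le v_0\le2$, for which $\cA$ has an isolated eigenvalue $z_0$ with $\im z_0>0$. This proves the claim.

Take a small circle around $z_0$, contained in $\im z>\frac12\im z_0$ and in the resolvent set of $\cA$. For small $\nu>0$, the Riesz projector $\Pi_\nu$ of the operator $\cA+O(\nu)$ in \eqref{eq:mono} for this circle is not zero. It commutes with ${\mathcal M}_\nu$, and on its range the spectrum of ${\mathcal M}_\nu$ lies in $\{|\zeta|\ge1+\pi\nu\,\im z_0\}$. Choose a smooth $f$ with $\Pi_\nu f\ne0$. Then $\|{\mathcal M}_\nu^nf\|_{L^2}$ grows exponentially in $n$. The real part of the corresponding $V$ is the required solution.
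\end{proof}

Fix $\nu$ and $\bar U$ as in Lemma \ref{lem:floquet}. We pass to the nonlinear equation by Grenier's scheme \cite{Gr}.

\begin{lem}
\label{lem:nonlin}
For every $\beta>0$ there exist $\psi\in C^\infty(\TT_\nu;\RR^2)$, a sequence $\delta\to0$, times $T=O(\log(1/\delta))$ and smooth solutions $U$ of \eqref{eq:two} on $[0,T]\times\TT_\nu$ such that
\[
U(0)=\bar U(0)+\delta\psi,\qquad|U-\bar U|\le\tfrac12,\qquad\max|\D_yU(T)|\ge\delta^\beta .
\]
\end{lem}

\begin{proof}
Let $E(t,t')$ be the propagator of \eqref{eq:lin}, acting on real functions. Since $|\bar U|\ge1$, the symmetrizer $S(\bar U)$ is smooth and periodic, and so $\|E(t,t')\|_{L^2\to L^2}\le Ce^{C(t-t')}$ for $t\ge t'$. The derivative $\D_y$ commutes with \eqref{eq:lin}, and the commutator with $\D_x$ involves only $\D_y$. Induction on the number of $x$-derivatives shows that $E(\sigma,0)$ satisfies \eqref{eq:crude}.

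By Lemma \ref{lem:floquet} its exponent $\gamma$ is positive. Put $\eps=\gamma\beta/6$ and $\gamma'=\gamma+\eps$. Lemma \ref{lem:rate} and periodicity in time give
\[
|E(t,t')f|_n\le Ce^{\gamma'(t-t')}|f|_{n'},\qquad t\ge t'\ge0 .
\]
Choose $\psi$ and a sequence $T\to\infty$ with $|E(T,0)\psi|_0\ge e^{(\gamma-\eps)T}$. Set $\delta=e^{-(\gamma+4\eps)T}$, so that $\delta e^{\gamma't}\le e^{-3\eps T}$ for $t\le T$.

We look for an approximate solution $U^a=\bar U+\sum_{j=1}^J\delta^jV_j$, with $V_1=E(t,0)\psi$ and $V_j(0)=0$ for $j\ge2$. Equating powers of $\delta$, we see that $V_j$ solves \eqref{eq:lin} with a source. This source is $\D_y$ of a sum of products of two or three $V_l$ whose indices add up to $j$, with smooth periodic coefficients. By Duhamel's formula and induction,
\[
|V_j(t)|_n\le C_{j,n}e^{j\gamma't}.
\]
On $[0,T]$, and in every $H^n$, we thus have $U^a-\bar U=O(e^{-3\eps T})$, and $U^a$ solves \eqref{eq:two} up to an error $O(e^{-3\eps(J+1)T})$.

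On the set of states within distance $1/2$ of the range of $\bar U$, the symmetrizer $S(U)$ is smooth. So the local existence theorem and the continuation principle for symmetric hyperbolic systems \cite[Chapter 2]{Ma} apply to the solution $U$ with $U(0)=U^a(0)$. As long as $|U-U^a|_3$ stays below a fixed small constant, the $H^3$ energy estimate gives
\[
|U-U^a|_3\le Ce^{(C_1-3\eps(J+1))T}.
\]
Here $C_1$ depends only on $\bar U$ once $T$ is large, and in particular not on $J$. Fix $J$ with $3\eps(J+1)\ge C_1+6\eps$. For large $T$ it follows that $U$ exists and is smooth on $[0,T]$, that $|U-\bar U|\le1/2$, and that
\[
U=\bar U+\delta V_1+O(e^{-6\eps T})\quad\text{in }H^3 .
\]

We have $\delta|V_1(T)|_0\ge e^{-5\eps T}$. The mean of $V_1$ in $y$ solves $\D_tV+Z\D_xV=0$, so its $L^2$ norm is constant. By the Poincar\'e inequality, $\delta|\D_yV_1(T)|_0\ge c_3e^{-5\eps T}$ for large $T$, with $c_3>0$. Since $\D_y\bar U=0$, we conclude that for large $T$
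\[
\max|\D_yU(T)|\ge e^{-6\eps T}=e^{-\gamma\beta T}\ge\delta^\beta .\qedhere
\]
\end{proof}

\subsection{Ill-posedness}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The discs $\Omega_n$ with center $z_n=(2^{-n},0)$ and radius $2^{-n-2}$ are disjoint. Let $\chi_n\in C_0^\infty(\Omega_n)$ be equal to $1$ on the concentric disc of radius $2^{-n-3}$.

Fix $n\ge1$ and put $N=n(2n+3)$. Apply Lemma \ref{lem:nonlin} with $\beta=1/N$, and define $\lambda$ by $\delta=\lambda^{-N}$. By \eqref{eq:scale} with $\rho=\lambda^{-n-1}$,
\[
U^n(t,x,y)=\lambda^{-n-1}U(\lambda t,\lambda x,\lambda^{2n+3}y)
\]
is a smooth solution of \eqref{eq:two} on $[0,t_n]\times\RR^2$, where $t_n=T/\lambda$. It is periodic in $(x,y)$ and never vanishes. As $\lambda\to\infty$, the time $t_n$, the two periods and $\sup|U^n|$ all tend to $0$. Moreover
\[
\|U^n(0)\|_{C^n}\le C\lambda^{-n-1}\big(\lambda^n+\delta\lambda^{n(2n+3)}\big)=O(\lambda^{-1}),
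\qquad
\max|\D_yU^n(t_n)|\ge\lambda^{n+2}\delta^\beta=\lambda^{n+1}.
\]
We can therefore choose $\lambda=\lambda_n$ so large that the following hold.
\begin{itemize}
\item[(a)] $\|\chi_nU^n(0)\|_{C^n}\le2^{-n}$.
\item[(b)] The characteristic speeds at the states $U^n$ are at most $2$ in every direction.
\item[(c)] $|\D_yU^n|>n$ at some interior point of the truncated cone
\[
K_n=\{0\le t\le t_n,\ |(x,y)-z_n|\le2^{-n-3}-2t\}.
\]
\end{itemize}
For (c) we use that the top of $K_n$ contains a whole period cell when $\lambda$ is large.

By (a), $U_0=\sum_{n\ge n_0}\chi_nU^n(0)$ belongs to $C_0^\infty$, and it tends to $0$ in $C^\infty$ as $n_0\to\infty$. Suppose that $U$ is a Lipschitz solution with this datum in some $[0,T)\times\omega$. This set contains $K_n$ for large $n$. In $K_n$ the difference $Y=U-U^n$ satisfies, almost everywhere,
\[
\D_tY+Z\D_xY+g'(U^n)\D_yY=-\big(g'(U)-g'(U^n)\big)\D_yU=O(|Y|),
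\]
and $Y=0$ on the base of $K_n$. Since $U^n$ does not vanish, $S(U^n)$ is a smooth symmetrizer for the left-hand side. By (b), the energy flux through the side of $K_n$ has the favorable sign, and Gronwall's inequality gives $Y=0$ in $K_n$. By (c), the Lipschitz constant of $U$ exceeds $n$ for all large $n$, a contradiction.
\end{proof}

\end{document}
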